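\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\dc}{d^{\mathrm c}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Non-concentration of almost-K\"ahler Calabi--Yau metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Starting from the non-integrable $d\dc$-lemma of Lejmi and Lejmi--Upmeier, we show that solutions of the Calabi--Yau equation on a closed $4$-manifold with a tamed almost-complex structure never concentrate. They obey uniform diameter and Sobolev bounds, and their blow-up cannot be confined to pseudoholomorphic curves. No smallness, curvature or symmetry assumption is made.

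We also show that the H\"ormander--Tian estimate fails for almost-K\"ahler potentials. The full $C^\infty$ estimates conjectured by Donaldson are not proved here.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\Omega)$ be a closed symplectic $4$-manifold, $J$ an almost-complex structure tamed by $\Omega$, and $\sigma$ a smooth volume form. The \emph{Calabi--Yau equation} asks for a $J$-compatible symplectic form $\omega$ with
\begin{equation}\label{CY}
\omega^2=\sigma,\qquad [\omega]=[\Omega].
\end{equation}
Donaldson~\cite{don} conjectured that its solutions satisfy $C^\infty$ a priori bounds, as in Yau's theorem~\cite{yau}. Weinkove~\cite{wei} treated structures with small Nijenhuis tensor. Tosatti--Weinkove--Yau~\cite{twy} proved the bounds under a curvature condition, and reduced the general case to an integral bound on a potential. That hypothesis was weakened in~\cite{tw-abp,gp}. Invariant data on torus bundles were studied in~\cite{tw-kt,flsv,bfv}. The best-known consequence of the conjecture, that tamed structures admit compatible forms, has recently been established~\cite{oai}, but as far as we know the estimates remain open.

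For general $J$, the best bound known to us is that $\omega$ has mass $O(r^2)$ in balls of radius $r$ (see~\cite[Section~5]{don} and~\cite[Section~5]{tw}). This is the growth of a pseudoholomorphic curve. It suggests that a sequence of solutions might concentrate along such a curve, as harmonic maps do along their bubbling set. Whether this can happen was left open.

Our main purpose is to show that it cannot. In Theorem~\ref{main} we find $p,\alpha>0$ such that all solutions satisfy
\[
\|\omega\|_{L^{1+p}}\leq C,\qquad \int_{B_r(x)}|\omega|\leq Cr^{2+\alpha}.
\]
Corollary~\ref{geometry} deduces uniform diameter and Sobolev bounds, whose K\"ahler counterparts are in~\cite{li,gpss}. In Section~\ref{sec-blowup} we prove that a non-empty blow-up set supports a positive $d\dc$-closed current which is not closed. It is therefore never contained in a finite union of curves. Section~\ref{sec-example} uses a current of this kind to show that the K\"ahler estimate behind the reduction in~\cite{twy} has no almost-K\"ahler analogue.

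The starting point is an idea of Lejmi~\cite{lej}, carried over to $K$-contact $5$-manifolds by Lejmi--Upmeier~\cite{lu}. The form $d\dc\psi$ is not $J$-invariant, but in dimension four its anti-invariant part is self-dual, so a Green operator can correct it. This gives $\omega=\Omega+d\dc\psi+db$, where $b$ is a singular integral of the trace of $\omega$. The mass bound alone would allow $b$ to diverge logarithmically. The new observation, in Section~\ref{sec-ddc}, is that the kernel cancels on every complex line, so that $b$ is \emph{bounded}.

\section{Preliminaries}

\subsection{The Calabi--Yau equation}
We take $M$ connected and all tensors smooth. Constants $c,C>0$ are \emph{uniform}: they do not depend on the solution $\omega$ of~\eqref{CY}, and one choice serves for all data $(\Omega,J,\sigma)$ in a $C^\infty$-compact set.

Let $F$ be the $J$-invariant part of $\Omega$, and put $g=F(\cdot,J\cdot)$ and $g_\omega=\omega(\cdot,J\cdot)$. Norms, balls and distances refer to $g$ unless they carry the subscript $\omega$. Functions are integrated against $\sigma$. We write $\dc h=-dh\circ J$. The $g$-self-dual forms split as
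\begin{equation}\label{split}
\Lambda^+=\R F\oplus\Lambda^{J,-},
\end{equation}
where $\Lambda^{J,-}$ denotes the anti-invariant forms. For the Nijenhuis tensor $N(X,Y)=[JX,JY]-[X,Y]-J[JX,Y]-J[X,JY]$ we have
\begin{equation}\label{nij}
(d\dc h)^{J,-}=\tfrac12\,\dc h\circ N,\qquad N(JX,Y)=-JN(X,Y).
\end{equation}

Define
\[
u=\frac{2\,\omega\wedge\Omega}{\sigma}=\tr_\omega F,\qquad
\Delta h=\frac{2\,\omega\wedge d\dc h}{\sigma}.
\]
Then $\Delta$ is the Laplace--Beltrami operator of $g_\omega$, and $\int u=2\int\Omega^2$. The two eigenvalues of $\omega$ relative to $F$ have product $\sigma/F^2$. Hence $u\geq c$ and $cu\leq|\omega|\leq Cu$, and $1$-forms satisfy
\begin{equation}\label{norms}
|\beta|_\omega^2\leq u|\beta|^2,\qquad
|\beta|^2\leq Cu|\beta|_\omega^2,\qquad
|2\beta\wedge\beta'\wedge\omega/\sigma|\leq|\beta|_\omega|\beta'|_\omega .
\end{equation}

We use two results of Tosatti--Weinkove--Yau. They are contained in the proofs of Theorems~3.1 and~1 of~\cite{twy}; for the second see also~\cite[Theorem~3.3]{tw}.

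\begin{prop}\label{TWY}
There is a uniform $A>0$ with $\Delta\log u\geq-Au$. A uniform bound for $u$ implies uniform bounds for $\omega$ in every $C^k$.
\end{prop}

The inequality is stated there for $\tr_F\omega$. This differs from $u$ by the fixed smooth factor $\sigma/F^2$, which only changes $A$. Multiplying by $u^m$ and integrating gives
\begin{equation}\label{grad}
m\int u^m|d\log u|_\omega^2\leq A\int u^{m+1}\qquad(m>0).
\end{equation}
We also use the Sobolev inequality of the fixed metric $g$,
\begin{equation}\label{sob}
\|h\|_{L^{4/3}}\leq C\int\bigl(|dh|+|h|\bigr).
\end{equation}

\subsection{Monotonicity}\label{coords}
Fix $x\in M$. Choose $g$-normal coordinates $z\in\mathbb C^2$ on $B_{r_0}(x)$, for a small uniform $r_0$, in which $J=J_0+O(|z|)$ with $J_0$ the standard structure. The operators $\partial,\db$ always refer to $J_0$. Put
\[
s=|z|^2,\qquad \omega_0=i\partial\db s,\qquad \vartheta=i\partial\db\log s\geq0 .
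\]
Conjugating $J$ to $J_0$ by an endomorphism $\mathrm{id}+O(|z|)$ gives
\begin{equation}\label{freeze}
\omega=\omega'+O(|z|u),\qquad\omega'\text{ positive and $J_0$-invariant}.
\end{equation}
In particular $\omega\wedge\omega_0$ is comparable to $u\sigma$. Concentration is measured by
\[
\nu(r)=\sup\Bigl\{t^{-2}\int_{B_t(x)}u\ \Bigm|\ x\in M,\ 0<t\leq r\Bigr\}.
\]
Note that $\nu(r)\geq cr^2$. Summing over dyadic shells gives
\begin{equation}\label{dyadic}
\int_{B_r(x)}|z|^{-1}u\leq Cr\,\nu(r).
\end{equation}
The first half of the next lemma is the known mass bound~\cite{don,tw}.

\begin{lem}\label{mono}
For $r\leq r_0$ we have $\nu(r)\leq C$ and $\int_{B_r(x)}|\omega\wedge\vartheta|\leq C\nu(r)$.
\end{lem}
\begin{proof}
Since $\omega$ is closed, Stokes' theorem gives
\[
n(r):=r^{-2}\int_{B_r(x)}\omega\wedge\omega_0=\int_{B_r(x)}\omega\wedge\vartheta .
\]
By~\eqref{freeze}, $\omega\wedge\vartheta\geq-C|z|^{-1}\omega\wedge\omega_0$. Thus $n'\geq-Cr^{-1}(r^2n)'$, which implies $n'\geq-2Cn$. It follows that $n(r)\leq Cn(r_0)\leq C$. For the second claim, integrate $|\omega\wedge\vartheta|\leq\omega\wedge\vartheta+C|z|^{-1}u\sigma$ and use~\eqref{dyadic}.
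\end{proof}

\section{A $d\dc$-lemma with bounded remainder}\label{sec-ddc}

Fix a smooth function $\chi\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and supported in $[0,1)$. In the coordinates of Subsection~\ref{coords} let $\chi_r=\chi(|z|/r)$.

\subsection{Cancellation}
A kernel of size $|z|^{-2}$ need not be uniformly integrable against $u$. The following ones can nevertheless be estimated.

\begin{lem}\label{cancel}
Let $q$ be a holomorphic quadratic form on $\mathbb C^2$ with $|q|\leq s$. Then
\[
\Bigl|\int\chi_r\,\frac{q}{s^2}\,\omega\wedge\omega_0\Bigr|\leq C\nu(r)\qquad(r\leq r_0).
\]
\end{lem}
\begin{proof}
Consider the $1$-form $a=qs^{-2}\db s-s^{-1}\partial q$. It satisfies $|a|\leq C|z|^{-1}$ and $|da|\leq C|z|^{-2}$. In the $(1,1)$-part of $da$ the two terms containing $\partial q$ cancel, leaving
\[
(da)^{1,1}=qs^{-2}\,\partial\db s-2qs^{-3}\,\partial s\wedge\db s .
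\]
Since $\partial\db\log s=s^{-1}\partial\db s-s^{-2}\partial s\wedge\db s$, this says that
\begin{equation}\label{identity}
\frac{q}{s^2}\,\omega_0=\frac{2q}{s}\,\vartheta-i(da)^{1,1}.
\end{equation}
Wedge~\eqref{identity} with $\chi_r\omega$ and integrate. The first term on the right contributes at most $C\nu(r)$ by Lemma~\ref{mono}. By~\eqref{freeze},
\[
\omega\wedge(da)^{1,1}=\omega\wedge da+O(|z|^{-1}u)\,\sigma,
\]
and the error is controlled by~\eqref{dyadic}. Finally, $\omega$ is smooth and closed, so Stokes' theorem has no contribution from the origin and
\[
\Bigl|\int\chi_r\,\omega\wedge da\Bigr|=\Bigl|\int d\chi_r\wedge a\wedge\omega\Bigr|\leq Cr^{-2}\int_{B_r(x)}u\leq C\nu(r).\qedhere
\]
\end{proof}

\subsection{The potential}
Recall that the kernel of a classical pseudodifferential operator of order $-2$ on a $4$-manifold is smooth off the diagonal. Near the diagonal it equals the inverse Fourier transform of the principal symbol, up to an error $O(|z|^{-1})$ (see~\cite[Chapter~7]{tay}). The operators below are built from $g$ and $J$ by inverting elliptic operators whose kernels have constant dimension. Their kernel estimates are therefore uniform.

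\begin{prop}\label{ddc}
Every solution of~\eqref{CY} can be written as
\begin{equation}\label{decomp}
\omega=\Omega+d\dc\psi+db,
\end{equation}
where $|b|\leq C$, $\psi\leq C$, $\int|\psi|\leq C$ and $|\psi(x)|\leq C\int\dist(x,\cdot)^{-2}u$. Moreover, for each $r\leq r_0$ we have $b=\gamma+\beta$ with
\begin{equation}\label{small}
|\beta|\leq C\nu(r),\qquad\|\gamma\|_{C^2}\leq C_r,
\end{equation}
where $C_r$ is uniform for fixed $r$.
\end{prop}
\begin{proof}
The operator $Lh=2F\wedge d\dc h/F^2$ is elliptic of index zero. By the maximum principle its kernel consists of the constants, and $1$ is not in its image. So for each function $v$ there are a unique constant $\ell(v)$ and a unique function $Pv$ with
\[
LPv=v-\ell(v),\qquad\int Pv=0.
\]
Here $|\ell(v)|\leq C\int|v|$, and $P$ is a classical operator with principal symbol $-|\zeta|^{-2}$. Its kernel is $-c|z|^{-2}+O(|z|^{-1})$ near the diagonal, and hence is bounded above. Take
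\[
v=\tr_F\omega-2,\qquad\psi=Pv.
\]
Since $-2\leq v\leq Cu$, the three bounds for $\psi$ follow.

The form $E=\omega-\Omega-d\dc\psi$ is exact. By~\eqref{split} and~\eqref{nij}, its self-dual part is given by
\[
2E^+=\ell(v)F-2\Omega^{J,-}-\dc\psi\circ N .
\]
Let $\delta$ and $\G$ be the codifferential and the Green operator of $g$, and put $b=\G\delta E$. Then $db=E$. As $E$ is closed, $\delta E=2\delta E^+$, so
\[
b=\G\delta\bigl(\ell(v)F-2\Omega^{J,-}\bigr)+Bv,\qquad Bv=-\G\delta(\dc Pv\circ N).
\]
The first summand is uniformly bounded in $C^2$.

The operator $B$ is classical of order $-2$. At $\zeta=g(V,\cdot)$, its principal symbol evaluated on $Y\in T_xM$ is a constant multiple of
\[
|V|^{-4}Q_Y(V),\qquad Q_Y(V)=g\bigl(V,JN(V,Y)\bigr).
\]
By~\eqref{nij} we have $Q_Y(JV)=-Q_Y(V)$. Thus $Q_Y$ is the real part of a holomorphic quadratic form, and in particular it is harmonic. For a harmonic quadratic form $Q$ on $\R^4$, the inverse Fourier transform of $Q(\zeta)|\zeta|^{-4}$ is a constant multiple of $Q(z)|z|^{-4}$ (see~\cite[Chapter~III, \S3.3]{ste}). So the kernel of $B$ satisfies
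\[
\mathcal K(x,z)(Y)=\frac{\operatorname{Re}q_Y(z)}{s^2}+O(|z|^{-1})\qquad(|Y|=1),
\]
with $q_Y$ holomorphic and $|q_Y|\leq Cs$. Define
\[
\beta(x)=\int_M\chi\bigl(\dist(x,y)/r\bigr)\,\mathcal K(x,y)\,v(y)\,dv_g(y),\qquad\gamma=b-\beta .
\]
Near $x$ we have $v\,dv_g=\frac12\omega\wedge\omega_0+O(|z|u+1)\,dv_g$. Lemma~\ref{cancel} and~\eqref{dyadic} now give
\[
|\beta|\leq C\bigl(\nu(r)+r\nu(r)+r^2\bigr)\leq C\nu(r).
\]
The rest of $\mathcal K$ is smooth and $\int|v|\leq C$, whence $\|\gamma\|_{C^2}\leq C_r$. Taking $r=r_0$ and applying Lemma~\ref{mono} shows that $|b|\leq C$.
\end{proof}

\section{Uniform estimates}

The term $db$ in~\eqref{decomp} prevents a direct use of the maximum principle. We replace it by integration against exponential weights, a device also used in~\cite{wei,twy}. Only the size of $b$ then matters.

\subsection{An integral estimate}

\begin{lem}\label{integral}
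Let $K\geq1$ and $\eta>0$. Suppose that a function $f\geq0$ and a $1$-form $\beta$ satisfy
\begin{equation}\label{subsol}
\Delta f\geq u-K+\frac{2\,\omega\wedge d\beta}{\sigma},\qquad\int f\leq K,\qquad|\beta|\leq\eta .
\end{equation}
Then $\int u^{1+p}\leq C$ for $0<p\leq(4A\eta^2)^{-1}$. If $\eta^2\leq(16A)^{-1}$, then $u\leq C$. Here $C$ may also depend on $K$, $\eta$ and $p$.
\end{lem}
\begin{proof}
Suppose that $\Delta Q\geq\kappa u-K'+2\omega\wedge d\beta'/\sigma$ with $|\beta'|\leq\eta'$. Multiply by $e^{tQ}$, where $t>0$, and integrate by parts. By~\eqref{norms}, the term containing $\beta'$ is at most $t\eta'\int e^{tQ}|dQ|_\omega\sqrt u$ in absolute value. Therefore
\begin{equation}\label{basic}
\frac t2\int e^{tQ}|dQ|_\omega^2+\Bigl(\kappa-\frac{t\eta'^2}{2}\Bigr)\int e^{tQ}u\leq K'\int e^{tQ}.
\end{equation}

First take $Q=f$ and $t=2Ap\leq(2\eta^2)^{-1}$. Then $\int e^{tf}(|df|_\omega^2+u)\leq C\int e^{tf}$. Since $|df|\leq C\sqrt u\,|df|_\omega$, inequality~\eqref{sob} gives $\|e^{tf}\|_{L^{4/3}}\leq C\int e^{tf}$. The set $\{f>R\}$ has volume at most $K/R$, so
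\[
\int e^{tf}\leq Ce^{tR}+C(K/R)^{1/4}\int e^{tf}.
\]
Choosing $R$ large, we obtain $\int e^{2Apf}\leq C$.

Next take $Q=\log u+2Af$ and $t=p$. By Proposition~\ref{TWY} we may use $\kappa=A$, $K'=2AK$ and $\eta'=2A\eta$. Then~\eqref{basic} gives $\int e^{pQ}u\leq4K\int e^{pQ}$. The part of the right side where $u>8K$ is absorbed by the left side. Elsewhere $e^{pQ}\leq(8K)^pe^{2Apf}$. Hence $\int u^{1+p}\leq\int e^{pQ}u\leq C$.

If $\eta^2\leq(16A)^{-1}$ we may take $p=4$, so $\int u^5\leq C$. For $m\geq4$, \eqref{norms} and~\eqref{grad} give
\[
\int|du^m|\leq Cm\Bigl(\int u^m|d\log u|_\omega^2\Bigr)^{1/2}\Bigl(\int u^{m+1}\Bigr)^{1/2}\leq Cm\int u^{m+1}.
\]
Put $m_k=3+(4/3)^k$ and $I_k=\int u^{m_k+1}$. As $m_{k+1}+1=\frac43m_k$, inequality~\eqref{sob} yields $I_{k+1}\leq(Cm_kI_k)^{4/3}$. Thus $I_k^{(3/4)^k}$ is bounded, and this quantity tends to $\sup u$.
\end{proof}

\subsection{Non-concentration}
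Higher integrability with small $p$ does not by itself improve the mass bound. We combine it with a Hardy inequality. This comes from the plurisubharmonicity of small powers of $|z|$, a variant of Chirka's function (see~\cite{ir}).

\begin{lem}\label{hardy}
For $0<\varepsilon<1$ there is a uniform $C_\varepsilon$ such that, for all $x\in M$ and all functions $h$,
\[
\int\dist(x,\cdot)^{2\varepsilon-2}\,h^2u\leq C_\varepsilon\int\bigl(|dh|_\omega^2+h^2u\bigr).
\]
\end{lem}
\begin{proof}
Let $w=s^\varepsilon$. Then $i\partial\db w\geq\varepsilon^2s^{\varepsilon-1}\omega_0$ and $d\dc w=2i\partial\db w+O(|z|^{2\varepsilon-1})$. By~\eqref{freeze} there are uniform $r,c_\varepsilon>0$ such that
\[
\Delta w\geq c_\varepsilon|z|^{2\varepsilon-2}u,\qquad|dw|_\omega^2\leq C|z|^{2\varepsilon-2}u\qquad(0<|z|<r).
\]
Put $k=\chi_rh$ and $I=\int|z|^{2\varepsilon-2}k^2u$, which is finite. Integration by parts produces no term at the origin, so
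\[
c_\varepsilon I\leq\int k^2\Delta w=-2\int k\langle dk,dw\rangle_\omega\leq CI^{1/2}\Bigl(\int|dk|_\omega^2\Bigr)^{1/2}.
\]
By~\eqref{norms}, $|dk|_\omega^2\leq2|dh|_\omega^2+Cr^{-2}h^2u$. This proves the estimate on $B_{r/2}(x)$. Outside this ball the weight is bounded.
\end{proof}

\begin{thm}\label{main}
Let $(M,\Omega)$ be a closed symplectic $4$-manifold, $J$ a tamed almost-complex structure and $\sigma$ a smooth volume form. There are uniform constants $p,\alpha\in(0,1)$ and $C$ such that every solution of~\eqref{CY} satisfies
\[
\int_M|\omega|^{1+p}\leq C,\qquad\int_{B_r(x)}|\omega|\leq Cr^{2+\alpha}\qquad(x\in M,\ r>0).
\]
\end{thm}
\begin{proof}
Let $\psi$ and $b$ be as in Proposition~\ref{ddc}, and put $f=C-\psi\geq0$. Wedging~\eqref{decomp} with $2\omega$ and using $\omega^2=\sigma$ gives
\begin{equation}\label{feq}
\Delta f=u-2+\frac{2\,\omega\wedge db}{\sigma}.
\end{equation}
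Since $|b|\leq C$, Lemma~\ref{integral} provides a uniform $p\in(0,1)$ with $\int u^{1+p}\leq C$.

By~\eqref{grad}, the function $h=u^{p/2}$ then satisfies $\int(|dh|_\omega^2+h^2u)\leq C$. Lemma~\ref{hardy} with $\varepsilon=p/2$ gives $\int_{B_r(x)}u^{1+p}\leq Cr^{2-p}$. By H\"older's inequality,
\[
\int_{B_r(x)}u\leq C\,r^{\frac{2-p}{1+p}}\,r^{\frac{4p}{1+p}}=Cr^{2+\alpha},\qquad\alpha=\frac p{1+p}.\qedhere
\]
\end{proof}

In particular, no weak limit of solutions charges a set of finite $2$-dimensional Hausdorff measure.

\subsection{Diameter and Sobolev bounds}
The passage from a mass bound to distances follows Li~\cite{li}.

\begin{cor}\label{geometry}
Every solution of~\eqref{CY} satisfies $\dist_\omega\leq C\dist^{\alpha/2}$ and
\[
\Bigl(\int|h|^{8/3}\Bigr)^{3/4}\leq C\int\bigl(|dh|_\omega^2+h^2\bigr)\qquad\forall h\in C^\infty(M).
\]
In particular, the metrics $g_\omega$ have uniformly bounded diameter and form a precompact set in the Gromov--Hausdorff topology.
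\end{cor}
\begin{proof}
The Lipschitz function $k=\dist_\omega(y,\cdot)$ has $|dk|\leq C\sqrt u$ almost everywhere. By Theorem~\ref{main}, $\int_{B_r(x)}|dk|\leq Cr^{3+\alpha/2}$ for all $x$ and $r$. Morrey's theorem~\cite[Theorem~7.19]{gt} gives the distance bound, and the last sentence follows from it.

By Theorem~\ref{main} and Proposition~\ref{ddc}, $|\psi|\leq C$. So the function $f$ in~\eqref{feq} is uniformly bounded. Let $\eta=1+\sup|b|$ and $t=(2\eta^2)^{-1}$. Multiplying~\eqref{feq} by $h^2e^{tf}$ and integrating by parts shows that $\int e^{tf}h^2u$ is at most
\[
\int e^{tf}\Bigl(2h^2-th^2|df|_\omega^2+2|h||dh|_\omega\bigl(|df|_\omega+\eta\sqrt u\bigr)+t\eta h^2|df|_\omega\sqrt u\Bigr).
\]
By Young's inequality the bracket is at most $2h^2+\frac12h^2u+8\eta^2|dh|_\omega^2$. Hence $\int h^2u\leq C\int(|dh|_\omega^2+h^2)$. Now apply~\eqref{sob} to $h^2$, using $|dh^2|\leq C(|dh|_\omega^2+h^2u)$.
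\end{proof}

\section{The blow-up set}\label{sec-blowup}

In this section $(\Omega_j,J_j,\sigma_j)$ converges smoothly to data $(\Omega,J,\sigma)$, and $\omega_j$ solves the corresponding equation~\eqref{CY}. The \emph{blow-up set} $S$ consists of the points having no neighbourhood on which the sequence $|\omega_j|$ is bounded. It is closed. By Proposition~\ref{TWY}, it is empty exactly when $(\omega_j)$ is bounded in every $C^k$.

\begin{defn}
A \emph{positive current} is a functional $T(\theta)=\int\theta(X,JX)\,dm(X)$ on $2$-forms, where $m$ is a finite positive measure on the unit tangent bundle. It is \emph{closed} if $T(d\gamma)=0$ for all $1$-forms $\gamma$. It is \emph{$d\dc$-closed} if $T(d\dc h)=0$ for all functions $h$.
\end{defn}

Theorem~\ref{main} shows that $b$ is, up to a small error, a form with bounded derivatives. We absorb this form by a duality argument in the style of Sullivan and Harvey--Lawson~\cite{sul,hl}.

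\begin{thm}\label{blowup}
If $S\neq\emptyset$, then $S$ contains the support of a positive current which is $d\dc$-closed but not closed.
\end{thm}
\begin{proof}
Suppose that $S\neq\emptyset$ and that every $d\dc$-closed positive current supported in $S$ is closed. Pass to a subsequence with $\sup|\omega_j|\to\infty$. It is still bounded on compact subsets of $M\setminus S$.

By Theorem~\ref{main}, $\nu(r)\leq Cr^\alpha$ uniformly in $j$. Applying Proposition~\ref{ddc} with a small fixed $r$, we get
\[
\omega_j=\Omega_j+d\dc_j\psi_j+d\gamma_j+d\beta_j,\qquad|2\beta_j|^2\leq(16A)^{-1},
\]
with $\gamma_j$ bounded in $C^2$. We may assume that $\gamma_j\to\gamma$ in $C^1$.

We claim that for some function $h$ the form $\frac12\Omega+d\gamma+d\dc h$ is positive on all complex lines over $S$. Otherwise the functions
\[
X\longmapsto\bigl(\tfrac12\Omega+d\gamma+d\dc h\bigr)(X,JX)
\]
on the unit tangent bundle over $S$ form an affine space which misses the open cone of positive continuous functions. The Hahn--Banach theorem then gives a non-zero positive current $T$, supported in $S$, with
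\[
T(d\dc h)=0\quad\forall h,\qquad\tfrac12T(\Omega)+T(d\gamma)\leq0 .
\]
By assumption $T$ is closed, and so $T(d\gamma)=0$ by $C^1$-approximation. But $T(\Omega)>0$, since $\Omega$ tames $J$. This contradiction proves the claim.

For large $j$, the form $\Theta_j=\frac12\Omega_j+d\gamma_j+d\dc_jh$ is therefore positive on $J_j$-complex lines over a fixed open neighbourhood $W$ of $S$. Thus $\omega_j\wedge\Theta_j\geq0$ on $W$. On $M\setminus W$ both factors are bounded, so $\omega_j\wedge\Theta_j\geq-C\sigma_j$ everywhere. Wedging
\[
\omega_j=\tfrac12\Omega_j+\Theta_j+d\dc_j(\psi_j-h)+d\beta_j
\]
with $4\omega_j$ gives, for a constant $K$ independent of $j$,
\[
\Delta_j(2h-2\psi_j)\geq u_j-K+\frac{2\,\omega_j\wedge d(2\beta_j)}{\sigma_j}.
\]
After adding a constant, $2h-2\psi_j$ is non-negative and bounded in $L^1$. The last assertion of Lemma~\ref{integral} now bounds $u_j$, a contradiction.
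\end{proof}

\begin{cor}\label{curves}
Suppose that $(\omega_j)$ is locally bounded outside a finite union of closed $J$-holomorphic curves and points. Then $(\omega_j)$ is bounded in $C^k(M)$ for every $k$.
\end{cor}
\begin{proof}
Let $T$ be a $d\dc$-closed positive current supported in this union. By Theorem~\ref{blowup} it suffices to show that $T$ is closed. After removing a finite set $Z$, the union is an embedded surface $\Sigma$ whose components $\Sigma_i$ are punctured closed Riemann surfaces~\cite{mw}.

Let $h=\rho\dist(\cdot,\Sigma)^2$, with $\rho\geq0$ supported near a point of $\Sigma$. Along $\Sigma$ we have $d\dc h(X,JX)=4\rho|X^\perp|^2$. So, away from $Z$, the current $T$ is carried by directions tangent to $\Sigma$. Testing with arbitrary functions and applying Weyl's lemma, we see that $T$ is given there by integration over $\Sigma$ against a non-negative harmonic function. Such a function is constant on each $\Sigma_i$.

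Subtracting the corresponding closed current $\sum c_i[\overline\Sigma_i]$ leaves a $d\dc$-closed positive current supported in $Z$. Testing it with $\rho\dist(\cdot,Z)^2$ shows that it vanishes.
\end{proof}

\begin{rem}
Corollary~\ref{curves} is a global statement. On $\mathbb C^2$, B\l{}ocki's potential $(1+|z_1|^2)|z_2|$ has constant Monge--Amp\`ere density and is singular exactly along a complex line~\cite{blo}.
\end{rem}

\begin{rem}
By Theorem~\ref{main}, $r^{-2}\int_{B_r(x)}u$ is uniformly small for small $r$. Donaldson's conjecture would thus follow from any $\varepsilon$-regularity theorem bounding $u(x)$ when this quantity is small. We do not know whether such a theorem holds.
\end{rem}

\section{Failure of the H\"ormander--Tian estimate}\label{sec-example}

Tosatti--Weinkove--Yau attach to a compatible form $\omega\in[\Omega]$ the potential $\varphi$ with
\[
\omega\wedge d\dc\varphi=2\,\omega\wedge(\omega-\Omega),\qquad\sup\varphi=0 .
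\]
They reduce the conjecture to a bound for $\int e^{-\tau\varphi}\,\Omega^2$ with some $\tau>0$. In the K\"ahler case this bound holds for small $\tau$ and \emph{all} forms in the class, by the estimate of H\"ormander and Tian (see~\cite[Remark~1.1]{twy}). We show that currents as in Theorem~\ref{blowup} can destroy it. The underlying symplectic manifold with boundary is that of Geiges and Mitsumatsu~\cite{gei,mit}.

\begin{prop}\label{example}
There are a closed almost-K\"ahler $4$-manifold $(M,\Omega,J)$ and compatible forms $\omega_\varepsilon\in[\Omega]$, bounded in every $C^k$, whose potentials satisfy $\int|\varphi_\varepsilon|\,\Omega^2\to\infty$ as $\varepsilon\to0$. In particular $\int e^{-\tau\varphi_\varepsilon}\,\Omega^2\to\infty$ for every $\tau>0$.
\end{prop}
\begin{proof}
Let $Y$ be the mapping torus of a hyperbolic automorphism of $T^2$ with positive eigenvalues. It has a coframe with
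\[
de^0=0,\qquad de^1=e^0\wedge e^1,\qquad de^2=-e^0\wedge e^2 .
\]
The dual vector fields $X_0,X_1,X_2$ preserve $\mu=e^0\wedge e^1\wedge e^2$. On $U=Y\times[-1,1]$, with last coordinate $t$, put
\[
V_1=X_0+3t\partial_t,\qquad V_2=\partial_t,\qquad JV_1=X_1,\qquad JV_2=X_2 .
\]
For functions $m,n$ of $t$, the form $\theta=d(me^1+ne^2)$ vanishes on $(V_1,V_2)$ and on $(X_1,X_2)$, and
\[
\bigl(\theta(V_i,X_k)\bigr)=\begin{pmatrix}m+3tm'&3tn'-n\\ m'&n'\end{pmatrix}.
\]
So $\theta$ is $J$-invariant when $m'=3tn'-n$, and compatible when this matrix is also positive definite. For $m=t^2+\varepsilon$ and $n=t$ it is symmetric, with determinant $3t^2+\varepsilon$.

Let $\lambda=t^2e^1+te^2$. On $Y\times\{t\}$ we have $\lambda\wedge d\lambda=2t^3\mu$, so both boundary components of $(U,d\lambda)$ are convex. Every closed contact $3$-manifold has a concave filling~\cite{eh}. Hence $d\lambda$ extends to a closed form $\widehat\omega$ on a closed manifold $M\supset U$, non-degenerate off $Y\times\{0\}$. Extend $J$ compatibly.

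Choose $n$ with compact support in $\{\frac12<|t|<1\}$ and $\int_0^1n=\int_0^{-1}n=\frac14$, and put $m=1+3tn-4\int_0^tn$. Then $m'=3tn'-n$, and $m$ vanishes near $t=\pm1$. For small $\varepsilon_0$ and $0<\varepsilon\leq\varepsilon_0$, the forms
\[
\omega_\varepsilon=\widehat\omega+\varepsilon\,d(me^1+ne^2)
\]
are compatible with $J$ and cohomologous. Let $\Omega=\omega_{\varepsilon_0}$ and $\kappa=\varepsilon_0-\varepsilon$.

For $|t|\leq\frac12$ we have $\Omega-\omega_\varepsilon=\kappa\,de^1$, so the $3$-form $\omega_\varepsilon\wedge(\dc\varphi_\varepsilon+2\kappa e^1)$ is closed there. Its restriction to $Y\times\{t\}$ is
\[
\bigl((4t^2+\varepsilon)\,\partial_t\varphi_\varepsilon+tX_0\varphi_\varepsilon+2\kappa t\bigr)\mu .
\]
Let $\Phi(t)\leq0$ be the $\mu$-average of $\varphi_\varepsilon$ over $Y\times\{t\}$. By Stokes' theorem, $(4t^2+\varepsilon)\Phi'+2\kappa t$ is constant. Integrating, we find
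\[
\Phi(t)+\Phi(-t)=2\Phi(0)-\frac\kappa2\log\Bigl(1+\frac{4t^2}{\varepsilon}\Bigr).
\]
This tends to $-\infty$ uniformly for $\frac14\leq t\leq\frac12$, which proves the first claim. The second follows from Jensen's inequality.
\end{proof}

\begin{rem}
Here $T(\theta)=\int_{Y\times\{0\}}\theta(X_0,X_1)\,\mu$ is a positive current. It is $d\dc$-closed, because $d\dc h(X_0,X_1)=(X_0^2+X_1^2+X_0)h$ at $t=0$. It is not closed, because $T(de^1)\neq0$. The volume forms $\omega_\varepsilon^2$ degenerate along its support, so Proposition~\ref{example} is not a counterexample to Donaldson's conjecture. It shows that any bound for $\varphi$ must use more than upper bounds for $\sigma$ and its derivatives.
\end{rem}

\end{document}
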